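\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Mir}{Mir}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}

\title{Fourier Modes in the Cusp and a Density Theorem for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that at most $O(q^{(n-1)(1-2\sigma)+\varepsilon})$ Hecke--Maass cusp forms of prime level $q$ and bounded Laplace eigenvalue on $\GL_n$ violate the Ramanujan conjecture by $\sigma$ or more at a fixed prime. The bound is unconditional and applies to the whole cuspidal spectrum of $\Gamma_0(q)$. It replaces the saving $q^{4\sigma}$ in Blomer's density theorem by $q^{2(n-1)\sigma}$. The proof follows a Poincar\'e series under repeated application of a short amplifier, whose action in the cusp is controlled by stratifying Fourier coefficients according to rank and denominator. As an application we obtain the Ramanujan bound in mean square for the Hecke eigenvalues $\lambda_\pi(p^\nu)$ with $p^\nu\le q^{n-1}$.
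\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $q$ be a prime, and let $\cF_T(q)$ be the set of cuspidal automorphic representations of $\GL_n(\A)$ generated by Maass forms for
\[
\Gamma_0(q)=\{\gamma\in\SL_n(\Z): \text{the last row of $\gamma$ is}\equiv(0,\dots,0,*) \bmod q\}
\]
whose archimedean parameters have absolute value at most $T$. For fixed large $T$ this family has size $\asymp q^{n-1}$. If $\alpha_1,\dots,\alpha_n$ are the Satake parameters of $\pi$ at a prime $p\ne q$, define $\sigma_p(\pi)\geq0$ by $\max_j|\alpha_j|=p^{\sigma_p(\pi)}$. The Ramanujan conjecture asserts that $\sigma_p(\pi)=0$. We count the exceptions by
\[
N_p(\sigma;q,T)=\#\{\pi\in\cF_T(q):\sigma_p(\pi)\ge\sigma\}.
\]

In Theorem \ref{thm:density} we prove, for all $n\ge3$ and $0\le\sigma\le\frac12$, that
\begin{equation}\label{eq:main}
N_p(\sigma;q,T)\ll_{n,p,T,\varepsilon}q^{(n-1)(1-2\sigma)+\varepsilon}.
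\end{equation}
The exponent interpolates linearly between the size of the family at $\sigma=0$ and the exponent $0$ at $\sigma=\frac12$, which is the edge of the generic unitary dual. In terms of the size of the family, the saving is independent of the rank.

One consequence, given in Corollary \ref{cor:mean}, is the mean value estimate
\begin{equation}\label{eq:mean}
\sum_{\pi\in\cF_T(q)}|\lambda_\pi(p^\nu)|^2\ll_{n,p,T,\varepsilon}(qp^\nu)^\varepsilon\,(q^{n-1}+p^\nu).
\end{equation}
This has the strength of the Ramanujan conjecture until the index reaches the size of the family.

\subsection{Background and earlier results}
Sarnak's density hypothesis \cite{Sa} interpolates between the tempered spectrum and the trivial representation, for which $\sigma=(n-1)/2$. For our family it predicts the exponent $n-1-2\sigma$. Versions of it are known for principal congruence subgroups \cite{AB,ABN} and for archimedean families \cite{Ja,AJ}. Cusp forms on $\GL_n$ are generic, so they stay far from the trivial representation, and one expects to do better.

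Blomer \cite{Bl} achieved this with the Kuznetsov formula and an analysis of $\GL_n$ Kloosterman sums. Extending results for $n=2$ \cite{Iw} and $n=3$ \cite{BBM}, he proved
\begin{equation}\label{eq:blomer}
N_p(\sigma;q,T)\ll q^{n-1-4\sigma+\varepsilon},
\end{equation}
as well as \eqref{eq:mean} for $p^\nu\ll q^2$. He suggested that this is as far as trace formulas can go. Lichtman and Pascadi \cite{LP} pointed out that \eqref{eq:blomer} is always of size $q^{n-O(1)}$, and sought a bound that decays as $\sigma\to\frac12$. Using Rankin--Selberg $L$-functions they obtained the exponent
\begin{equation}\label{eq:LP}
\min\left\{\frac{(n-1)(1-2\sigma)}{2\sigma},\ \frac{n^2+1}{2\sigma}\Big(\frac12-\frac1{n^2+1}-\sigma\Big)\right\}+\varepsilon,
\end{equation}
which is nontrivial only for $\sigma>\frac14$. Thus for $\sigma\le\frac14$ no saving larger than one power of $q$ was available in any rank.

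For $n=3$ the bound \eqref{eq:main} agrees with \eqref{eq:blomer}. For $n\ge4$ it is stronger than \eqref{eq:blomer} and than the first term of \eqref{eq:LP} whenever $0<\sigma<\frac12$. It is also stronger than the second term of \eqref{eq:LP} for $\sigma\le\frac12-\frac1{n^2-2n+3}$. This leaves only a short interval below the Luo--Rudnick--Sarnak bound $\frac12-\frac1{n^2+1}$.

\subsection{Method of proof}
We take a Poincar\'e series $u_0$ and a Hecke operator $S$ of length $L\asymp q^\eta$, whose eigenvalue on a typical exceptional form is about $L^\sigma$. The aim is to show that $S^\nu u_0$ has essentially bounded $L^2$-norm as long as $L^\nu\le q^{n-1}$.

View the points of the automorphic quotient as lattices. Where the lattice is well rounded, only a few translates of the mirabolic subgroup contribute to $S^\nu u_0$, and Cauchy's inequality is enough. Elsewhere there is a gap in the successive minima, and we expand along the corresponding unipotent radical. If the gap is chosen correctly, the constant term vanishes and only frequencies with denominator exactly $q$ matter. We stratify these by rank and expand again, until the process terminates. The resulting spaces are induced from a tempered representation and from automorphic forms of smaller rank. The denominator $q$ forces these automorphic forms to have \emph{level one}. So only finitely many cusp forms $f$, independent of $q$, can make the norm grow in the cusp.

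We design $S$ to cancel their effect. If $f$ is further from being tempered than the forms we are counting, a polynomial in the Satake parameters at $p$ annihilates it. Otherwise a form $\pi$ of level $q$ could share its parameters at $p$ with $f$. In that case we subtract a sum over primes that reproduces the eigenvalue of $f$ and is small on almost every $\pi$.

Several ingredients are adapted from earlier work. Annihilating Eisenstein series by Hecke operators is an idea of Lindenstrauss and Venkatesh \cite{LV}. The iterated Fourier expansion is modelled on that of Piatetski-Shapiro and Shalika \cite{Sk}, and it ends in coefficients of the kind studied in \cite{GGS}. Lemma \ref{lem:middle}(b) is an operator version of the Tur\'an--Kubilius inequality. Lemma \ref{lem:few} uses Linnik's device of taking high powers, as in \cite{DK}. The bound for the first Fourier coefficient is the one used in \cite{Bl}, and Tur\'an's power sums enter as in \cite{LP}.

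\subsection{Discussion}
We do not estimate any Kloosterman sums. The primality of $q$ is essential in Lemma \ref{lem:ends}: for composite $q$, forms whose level is a proper divisor of $q$ would appear there. Unlike \cite{Bl} and \cite{LP}, we treat only finite places $p$. The implied constants depend on the level one cusp forms of smaller rank, and we do not make them explicit.

\section{Notation and Background}

We fix $n\ge3$, $p$, $T$ and $0<\eta<1/(10n^2)$. The prime $q$ is large in terms of these, and $Q=q^{n-1}$. Implied constants may depend on $n,p,T,\eta$, but those occurring \emph{in exponents} depend only on $n$. The letter $\ell$ denotes a prime different from $q$.

\subsection{Groups and lattices}
The group $G=\GL_n$ acts on the right on the space $V=\Q^n$ of row vectors. Let $Z$ be its center and $U$ the upper triangular unipotent subgroup. Let $V_k$ be the span of $e_{n-k+1},\dots,e_n$, let $P_k$ be its stabilizer, and let $U_k$ be the unipotent radical of $P_k$. The stabilizer of $e_n$ is $\Mir$, so that $P_1=Z\cdot\Mir$. We write $\psi$ for the standard character of $\A/\Q$ and for the usual generic character of $U(\A)$.

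Let $K_0(q)\subseteq G(\widehat\Z)$ be the stabilizer of $q\widehat\Z^n+\widehat\Z e_n$, and put $\K=\SO(n)K_0(q)$. For a subgroup $H\subseteq G$ put
\[
X_H=Z(\A)H(\Q)\backslash G(\A).
\]
We use the Haar measure that is independent of $q$ at infinity and gives the image of $K_0(q)$ volume one. The members of $\cF_T(q)$ are generated by $\K$-invariant functions on $X_G$.

To $x\in G(\A)$ we attach the lattice
\[
\Lambda_x=\{v\in V: vx_{\mathrm{fin}}\in q\widehat\Z^n+\widehat\Z e_n\},
\]
with the multiple of the norm $\|vx_\infty\|$ that makes its covolume one. Its successive minima $\varrho_1(x)\le\dots\le\varrho_n(x)$ are functions on $X_G$. Every rational subquotient of $V$ inherits a lattice and a norm. On the graded pieces of a flag, these do not change when $x$ is multiplied on the left by an adelic point of the unipotent radical of the stabilizer of the flag.

Let $r_k^-(x)$ be the last minimum of the lattice in $V_k$, and $r_k^+(x)$ the first minimum of the lattice in $V/V_k$. For $y\ge2$ and $R\ge0$ define the $U_k(\A)$-invariant set
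\[
\cR_k(y,R)=\{x\in X_{P_k}: r_k^+(x)\ge y\max(r_k^-(x),R)\}.
\]

\begin{lemma}\label{lem:regions}
Each $\cR_k(y,R)$, $1\le k<n$, injects into $X_G$. Outside the union of their images we have $\varrho_n\ll y^n\max(1,R)$.
\end{lemma}
\begin{proof}
On $\cR_k(y,R)$ the space $V_k$ is spanned by the lattice vectors of length at most $\varrho_k$, which gives injectivity. Any point of $X_G$ has a representative for which $V_k$ is spanned by vectors realizing the first $k$ minima. Then $r_k^-=\varrho_k$ and $r_k^+\ge\varrho_{k+1}-k\varrho_k$. Outside the images we therefore have $\varrho_{k+1}\ll y\max(\varrho_k,R)$ for every $k$, while $\varrho_1\ll1$.
\end{proof}

\subsection{Hecke operators}
We identify the spherical Hecke algebra of $\GL_d(\Q_\ell)$ with the symmetric Laurent polynomials in $\alpha_1,\dots,\alpha_d$. The normalization is such that $T_\ell=\sum\alpha_j$ is $\ell^{-(d-1)/2}$ times the sum over sublattices of index $\ell$. A homogeneous symmetric polynomial of degree $e$ then involves only sublattices of index $\ell^e$. The opposite normalization would replace $\pi$ by its contragredient and leave $\sigma_p(\pi)$ unchanged.

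We write $a_\pi(\ell^e)=\sum\alpha_j^e$ and $\lambda_\pi(\ell)=a_\pi(\ell)$. The archimedean parameter is $\mu_\pi$, and $|\mu|=\max|\mu_j|$. The parameters of a unitary representation are stable under $\alpha\mapsto1/\overline\alpha$ and satisfy $|\alpha_j|\le\ell^{(d-1)/2}$. If $\pi$ is unitary and cuspidal, then \cite{LRS}
\begin{equation}\label{eq:LRS}
\sigma_\ell(\pi)\le\tfrac12-\tfrac1{d^2+1},
\end{equation}
and the same bound holds for the real parts of $\mu_\pi$.

By a \emph{level one form} we mean a cuspidal representation $f$ of some $\GL_d(\A)$, $d\ge1$, with trivial central character and a nonzero vector fixed by $\SO(d)\GL_d(\widehat\Z)$. Let $f[s]$ be its twist by a power of $|\det|$ that multiplies the parameters at each $\ell$ by $\ell^s$ and shifts $\mu_f$ by $s$. We need two facts about these forms.

The first follows from the work of Langlands \cite{La} and M\oe glin--Waldspurger \cite{MW}. Suppose that a representation in the spectral decomposition of $L^2(\GL_d(\Q)\backslash\GL_d(\A))$ has a vector fixed by $\SO(d)\GL_d(\widehat\Z)$. Then there are level one forms $f_i$ and complex numbers $s_i$ such that, at every place, its parameters are those of
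\begin{equation}\label{eq:isobaric}
f_1[s_1]\boxplus\dots\boxplus f_r[s_r].
\end{equation}

The second is the prime number theorem. For fixed level one forms $f,f'$, summing over all primes up to $X$,
\begin{equation}\label{eq:PNT}
\sum_{\ell\le X}\lambda_f(\ell)\overline{\lambda_{f'}(\ell)}\log\ell=\delta_{f,f'}X+o(X).
\end{equation}
With prime powers included, this follows from the nonvanishing of Rankin--Selberg $L$-functions on the line $\operatorname{Re}s=1$ \cite{Sh}, by applying the Wiener--Ikehara theorem to $|a_f+\zeta a_{f'}|^2$ for $\zeta^4=1$. Jiang \cite[Theorem 1.1]{Ji} has proved Hypothesis H, namely that $\sum_\ell|a_f(\ell^e)|^2(\log\ell)^2\ell^{-e}<\infty$ for each $e\ge2$. Together with \eqref{eq:LRS} for large $e$, this shows that the higher prime powers contribute $o(X)$.

\section{The amplifier}

Fix $\sigma\in\eta\Z\cap[0,\frac12]$ and a power $L=p^e$ with $q^\eta\le L\ll q^\eta$. The amplifier has three factors.

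Choose a smooth bi-$\SO(n)$-invariant probability density $h_0$ on $\SL_n(\R)$, supported on matrices with $\|y^{\pm1}\|\le\exp(\eta)$. By shrinking the support we may assume that its spherical transform satisfies $|\widehat h_0(\mu)|\ge\exp(-\eta)$ for $|\mu|\le T$. Choose $T_1\geq 1$ so that $|\widehat h_0(\mu)|\le\exp(-n)$ for all unitary parameters with $|\mu|>T_1$. Let $h$ be the operator of convolution by $h_0$, iterated $\lceil\log L\rceil$ times. Then
\begin{equation}\label{eq:h}
\|h\|\le1,\qquad|\widehat h(\mu)|\gg L^{-\eta}\quad(|\mu|\le T),\qquad|\widehat h(\mu)|\le L^{-n}\quad(|\mu|>T_1).
\end{equation}
Moreover $\|Dhg\|\ll_D\|g\|$ for every $D$ in the enveloping algebra of $\mathfrak{gl}_n(\R)$.

Let $\cE$ be the set of level one forms $f$ on $\GL_d$, $d\le n-2$, with $|\mu_f|\le2T_1$. This set is finite and independent of $q$. Let $\cE^+$ consist of those $f\in\cE$ with $\sigma_p(f)\ge\sigma+2\eta$, and let $\cE^-$ be the rest. The second factor is the Hecke operator at $p$ given by
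\[
A=\prod_{f\in\cE^+}\ \prod_{i\ne j}\big(\alpha_i/\alpha_j-p^{2\sigma_p(f)}\big).
\]
It does not depend on $q$, and
\begin{equation}\label{eq:A}
|A(\pi)|\gg1\qquad\text{if }\sigma_p(\pi)<\sigma+\eta.
\end{equation}
A form $f\in\cE^+$ has two parameters $\alpha$ and $1/\overline\alpha$ with ratio $p^{2\sigma_p(f)}$. Hence $A$ vanishes on every set of parameters that contains those of a twist $f[s]$.

The third factor deals with $\cE^-$.

\begin{lemma}\label{lem:interpolation}
There are complex numbers $c_\ell$, supported on primes $L^{1-\eta}\le\ell\le L^{1+\eta}$, such that
\begin{equation}\label{eq:c}
\|c\|:=\Big(\sum|c_\ell|^2\Big)^{1/2}\le\min\big(1,L^{\sigma-1/2+3\eta}\big)
\end{equation}
and
\begin{equation}\label{eq:interpolation}
\Big|a_f(L)L^s-\sum_\ell c_\ell\lambda_f(\ell)\ell^s\Big|\le1\qquad\text{for all }f\in\cE^-,\ |s|\le T_1.
\end{equation}
\end{lemma}
\begin{proof}
Put $\theta=\max_{f\in\cE^-}\sigma_p(f)$, $\kappa=L^{\theta-1/2+\eta}$ and $\delta=L^{-T_1}$. By \eqref{eq:LRS} and the definition of $\cE^-$, the number $\kappa$ is at most the right side of \eqref{eq:c}. It suffices to approximate $a_f(L)$ uniformly within $\delta$ by $\sum c_\ell\lambda_f(\ell)(\ell/L)^s$, with $\|c\|\le\kappa$.

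Let $(\nu_f)_{f\in\cE^-}$ be complex measures on the disc $|s|\le T_1$ whose total variations add up to one. Put $\Gamma_f(t)=\int\exp(st)\,d\nu_f(s)$, and let $\Gamma(t)$ be the vector with these entries. By the Hahn--Banach theorem the approximation exists provided that, for all such measures,
\begin{equation}\label{eq:dual}
\Big|\sum_fa_f(L)\Gamma_f(0)\Big|\le\delta+\kappa\Big(\sum_{L^{1-\eta}\le\ell\le L^{1+\eta}}\Big|\sum_f\lambda_f(\ell)\Gamma_f\big(\log\tfrac\ell L\big)\Big|^2\Big)^{1/2}.
\end{equation}
The left side is $O(L^\theta|\Gamma(0)|)$, so we may assume that $|\Gamma(0)|\ge\delta/L$.

For a large constant $C_1$ put $\Phi(t)=\Gamma(t)\exp(-C_1t^2/\log L)$, $t\in\R$. Since $|\Gamma(t)|\le\exp(T_1|t|)$, we have $|\Phi(t)|<\delta/L$ for $|t|\ge\frac\eta2\log L$. So the maximum $\Phi^*\ge|\Gamma(0)|$ of $|\Phi|$ is attained at some $|t_0|\le\frac\eta2\log L$. The Fourier transform of a Gaussian gives
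\[
|\widehat\Phi(\tau)|\ll(\log L)^{1/2}L^{(T_1^2-(|\tau|-T_1)^2)/4C_1}\qquad(|\tau|\ge T_1).
\]
For a large constant $C_2$, the frequencies $|\tau|>C_2$ therefore contribute at most $\delta/L\le\Phi^*$ to $\Phi$ and to $\Phi'$. Bernstein's inequality for the remaining frequencies shows that $|\Phi'|\ll\Phi^*$ everywhere.

Let $\mathcal P$ be the set of primes with $t_0\le\log(\ell/L)\le t_0+\rho$, where $\rho>0$ is a small constant. These primes lie in the range of summation in \eqref{eq:dual}, and $|\mathcal P|\gg L^{1-\eta}$. By \eqref{eq:PNT},
\[
\sum_{\ell\in\mathcal P}\Big|\sum_f\lambda_f(\ell)\Phi_f(t_0)\Big|^2=(1+o(1))|\mathcal P|\Phi^{*2},\qquad\sum_{\ell\in\mathcal P}\sum_f|\lambda_f(\ell)|^2\ll|\mathcal P|.
\]
Replacing $t_0$ by $\log(\ell/L)$ changes $\Phi$ by $O(\rho\Phi^*)$. If $\rho$ is small enough, the first sum therefore remains $\gg|\mathcal P|\Phi^{*2}$. Replacing $\Phi$ by $\Gamma$ can only increase it. Thus the last term of \eqref{eq:dual} is $\gg L^{\theta+\eta/2}|\Gamma(0)|$, and \eqref{eq:dual} holds for large $q$.
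\end{proof}

Let $\Theta=\sum\alpha_j^e$ be the Hecke operator at $p$ with eigenvalue $a_\pi(L)$. We define
\[
Y=\sum_\ell c_\ell T_\ell,\qquad\Delta=\Theta-Y,\qquad S=hA\Delta.
\]
The operators $\Theta$, $Y$ and $\Delta$ make sense on $\GL_d$ for every $d\le n$, and have norm $O(L^n)$ in any unitary representation. They are \emph{additive}: the value on a union of sets of parameters is the sum of the values.

\section{Fourier modes in the cusp}

\subsection{The stratification by rank}
A \emph{mode} $\xi$ consists of a rational flag $0=E_0\subsetneq\dots\subsetneq E_t=V$, with blocks $B_i=E_i/E_{i-1}$, together with linear maps $\xi_i:B_i\to B_{i+1}$ for $1\le i<t$. Let $N$ be the unipotent radical of the stabilizer of the flag. For $u\in N$, the map $u-1$ induces maps $u_i:B_{i+1}\to B_i$. We put
\[
\psi_\xi(u)=\psi\Big(\sum_i\tr(u_i\xi_i)\Big),\qquad g_\xi(x)=\int_{N(\Q)\backslash N(\A)}g(ux)\overline{\psi_\xi(u)}\,du.
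\]
Let $H_\xi\supseteq N$ be the stabilizer of the mode in $G$. Let $\cH_\xi\subseteq L^2(X_{H_\xi})$ be the space of functions that transform by $\psi_\xi$ under $N(\A)$.

We call a map between subquotients of $V$ \emph{integral at $x$} if it respects the lattices induced by $\Lambda_x$. We write $\|\xi\|_x$ for the largest operator norm of the $\xi_i$ at $x$.

\begin{lemma}\label{lem:frequency}
Let $g$ be left $N(\Q)$-invariant and right $\K$-invariant. If $g_\xi(x)\ne0$, then every $q\xi_i$ is integral at $x$. If $g$ is smooth, then for every $j\geq 1$
\[
\|\xi\|_x^j\,|g_\xi(x)|\ll_j\sum_D|(Dg)_\xi(x)|,
\]
where $D$ runs over the monomials of degree $j$ in a fixed basis of $\mathfrak{gl}_n(\R)$.
\end{lemma}
\begin{proof}
If $g_\xi(x)\neq0$, then $\psi_\xi$ is trivial on $N(\A_{\mathrm{fin}})\cap x_{\mathrm{fin}}K_0(q)x_{\mathrm{fin}}^{-1}$. This group contains every $u\in N(\A_{\mathrm{fin}})$ with $u-1\in q\operatorname{End}(\Lambda_x\otimes\widehat\Z)$, which gives the first claim.

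Left differentiation along $X\in\operatorname{Lie}N(\R)$ multiplies $g_\xi$ by $\pm2\pi i\sum\tr(X_i\xi_i)$. At $x$ it agrees with right differentiation along $x_\infty^{-1}Xx_\infty$. We can choose $X$ so that the latter has norm one and the multiplier has size $\gg\|\xi\|_x$.
\end{proof}

Fix $k$. Fourier expansion along $U_k$ decomposes $L^2(X_{P_k})$ into the spaces $\cH_{\xi^0}$, where $\xi^0$ runs over representatives for the $P_k(\Q)$-orbits of maps $V_k\to V/V_k$. We refine each mode with $\xi^0\ne0$ by repeating the following step.

If $0\ne\ker\xi_1\ne B_1$, insert $\ker\xi_1$ into the flag. Otherwise, if $0\ne\im\xi_{t-1}\ne B_t$, insert the preimage of $\im\xi_{t-1}$ in $V$. The new unipotent radical $N'$ is normal in $H_\xi$, and $N'/N$ is abelian. The extensions of $\psi_\xi$ to $N'(\Q)\backslash N'(\A)$ are the characters $\psi_{\xi'}$, where $\xi'$ consists of the maps induced by $\xi$ and an arbitrary map between the two new blocks. By Parseval's identity and unfolding, $g\mapsto(g_{\xi'})$ is a $G(\A)$-equivariant isometry
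\[
\cH_\xi\longrightarrow\bigoplus_{\xi'\bmod H_\xi(\Q)}\cH_{\xi'}.
\]

After fewer than $n$ steps we reach \emph{terminal} modes. For these, define $j_0$ by $E_{j_0}=V_k$. Then $\xi_{j_0}$ is bijective. The maps before it are injective, except that $\xi_1$ may be zero. The maps after it are surjective, except that $\xi_{t-1}$ may be zero. Put $a=\dim B_1$ if $\xi_1=0$, and $a=0$ otherwise. Put $b=\dim B_t$ if $\xi_{t-1}=0$, and $b=0$ otherwise. The blocks joined by nonzero maps are the \emph{middle blocks}. Their total dimension is $m=n-a-b\ge2$.

Merging the middle blocks gives a parabolic subgroup with Levi quotient $M=\GL_a\times\GL_m\times\GL_b$. The character $\psi_\xi$ is trivial on its unipotent radical, and the image of $H_\xi$ in $M$ contains $\GL_a\times\GL_b$. By induction in stages, $\cH_\xi$ is unitarily induced from the analogous space $\cH_\xi^M$ of functions on $M(\A)$. Away from $q$, the spherical Hecke algebras of the three factors therefore act on $\cH_\xi^\K$. A Hecke operator of $G$ acts by evaluation on the union of the three sets of parameters. Writing a superscript for the factor, we have in particular
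\begin{equation}\label{eq:additive}
\Delta=\Delta^{(a)}+\Delta^{(m)}+\Delta^{(b)}.
\end{equation}
The space of Whittaker functions in $L^2(X_U)$ is the special case in which the flag is complete and $m=n$.

\subsection{The middle blocks}
We say that $\ell$ is \emph{good at $x$} if every nonzero $\xi_i$ respects the $\Z_\ell$-lattices induced by $\Lambda_x$, with torsion-free cokernel. Otherwise $\ell$ is \emph{bad at $x$}.

\begin{lemma}\label{lem:middle}
Let $\xi$ be terminal and $g\in\cH_\xi^\K$.
\begin{enumerate}
\item[(a)] The parameters of $\GL_m$ at $\ell$ that occur in $\cH_\xi^\K$ have absolute value one. In particular $\Theta^{(m)}$ and $T_\ell^{(m)}$ have norm at most $n$.
\item[(b)] If at most $w$ primes are bad at each point of the support of $g$, then
\[
\|Y^{(m)}g\|\le2n\sqrt{w+1}\,\|c\|\,\|g\|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Taking absolute values of functions, we can majorize the matrix coefficients of $\cH_\xi^M$ by those of the space in which $\psi_\xi$ is replaced by $1$. That space is parabolically induced from $L^2(Z(\A)H'(\Q)\backslash M'(\A))$, where $M'=\prod\GL(B_i)$ and $H'$ is the image of $H_\xi$.

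An element of $H'$ is determined on all middle blocks by its action on either one of $B_{j_0}$ and $B_{j_0+1}$. So if we delete one middle factor $\GL(B_i)$ from $M'$, the group $Z(\A)H'(\Q)$ projects isomorphically onto a closed subgroup of what remains. Hence $\GL(B_i)(\A)$ acts by a multiple of its regular representation. The induced space is therefore tempered for $\GL_m(\Q_\ell)$. By \cite{CHH} its spherical matrix coefficients are bounded by the Harish-Chandra function $\Xi$. The same bound then holds in $\cH_\xi^M$, and by \cite{CHH} again the spherical part of $\cH^M_\xi$ is tempered.

(b) We drop the superscript. Let $I_\ell$ be multiplication by the indicator function of the set where $\ell$ is bad. It commutes with $T_{\ell'}$ for $\ell'\ne\ell$.

If $\ell$ is good, then the $\Z_\ell$-lattices in all middle blocks are determined by the one in $B_{j_0}$, and also by the one in $B_{j_0+1}$. Passing to a sublattice of index $\ell$ changes the lattice in exactly one block. So $\ell$ cannot be good both before and after. This means that $(1-I_\ell)T_\ell(1-I_\ell)=0$, that is,
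\[
T_\ell=T_\ell I_\ell+I_\ell T_\ell(1-I_\ell).
\]
By (a), Cauchy's inequality and $\sum\|I_\ell g\|^2\le w\|g\|^2$, we have
\[
\Big\|\sum c_\ell T_\ell I_\ell g\Big\|\le n\sqrt w\,\|c\|\,\|g\|.
\]
The function $g_\ell=I_\ell T_\ell(1-I_\ell)g$ is supported where $\ell$ is bad and at most $w$ other primes are bad. Hence at most $w+1$ of the $g_\ell$ are nonzero at any point, and
\[
\Big\|\sum c_\ell g_\ell\Big\|^2\le(w+1)\sum|c_\ell|^2\|g_\ell\|^2\le(w+1)n^2\|c\|^2\|g\|^2.\qedhere
\]
\end{proof}

\subsection{The end blocks}
The next lemma is the place where the denominator of the first frequency is used.

\begin{lemma}\label{lem:ends}
Let $\xi$ be a terminal mode obtained from $\xi^0$. Suppose that $g\in\cH_\xi^\K$ vanishes at every $x$ at which $\xi^0$ is integral over $\Z_q$. Then
\[
\|hA(\Delta^{(a)}+\Delta^{(b)})g\|\ll\|g\|.
\]
\end{lemma}
\begin{proof}
Suppose that $g(x)\ne0$, and put $\Lambda=\Lambda_x\otimes\Z_q$. The component at $q$ of $xK_0(q)x^{-1}$ is the stabilizer of $\Lambda$ and of the kernel of a nonzero functional $\omega:\Lambda\to\mathbb F_q$. Let $\Lambda_k$ be the part of $\Lambda$ in $V_k\otimes\Q_q$. The stabilizer contains $1+X$ for every $X:\Lambda/\Lambda_k\to\Lambda_k\cap\ker\omega$, and $\psi_{\xi^0}$ must be trivial on these elements. So $\xi^0$ maps $\Lambda_k\cap\ker\omega$ into $\Lambda/\Lambda_k$.

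Since $\xi^0$ is not integral on $\Lambda_k$, it follows that $\omega$ is nonzero on $\Lambda_k$. It also follows that $\omega$ vanishes on $\Lambda_k\cap\ker\xi^0$, for otherwise this sublattice and $\Lambda_k\cap\ker\omega$ would generate $\Lambda_k$. If $a>0$ then $B_1\subseteq\ker\xi^0$, and in any case $V_k\subseteq E_{t-1}$. We can therefore split $\Lambda=\Lambda^{(a)}\oplus\Lambda^{(m)}\oplus\Lambda^{(b)}$, compatibly with the flag, so that $\omega$ vanishes on the first and last summands. The stabilizer then contains $\GL(\Lambda^{(a)})\times\GL(\Lambda^{(b)})$.

Thus, as a function on $\GL_a(\A)\times\GL_b(\A)$, the function $g$ is invariant under a maximal compact subgroup at $q$. It is spherical at the other places because it is $\K$-invariant. This group acts on $\cH_\xi^M$ by a multiple of its automorphic $L^2$-space. Consequently, in the spectral decomposition of $g$, the parameters of $\GL_a$ and $\GL_b$ together have the form \eqref{eq:isobaric}.

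It remains to bound the multiplier $\widehat h\cdot A\cdot(\Delta^{(a)}+\Delta^{(b)})$ on this spectrum. We always have $A\ll1$. If the full archimedean parameter satisfies $|\mu|>T_1$, the multiplier is $O(1)$ by \eqref{eq:h}. Otherwise $|s_i|\le T_1$, because $s_i$ is an average of coordinates of $\mu$, and so every $f_i$ lies in $\cE$. If some $f_i$ lies in $\cE^+$, then $A=0$. If all of them lie in $\cE^-$, then $|\Delta^{(a)}+\Delta^{(b)}|\le n$ by additivity and \eqref{eq:interpolation}.
\end{proof}

\subsection{The amplifier in the cusp}
For $g\in L^2(X_{P_k})^\K$, let $g^\flat(x)$ be the sum of $g_{\xi^0}(x)$ over those $\xi^0:V_k\to V/V_k$ that are integral at $x$, including $\xi^0=0$. By Lemma \ref{lem:frequency}, integrality is here a condition at $q$ only. So $g\mapsto g^\flat$ is an orthogonal projection that commutes with $S$.

\begin{proposition}\label{prop:cusp}
Let $g\in L^2(X_{P_k})^\K$. Suppose that on its support all successive minima of the lattices in $V_k$ and $V/V_k$ lie between $q^{-O(1)}$ and $q^{O(1)}$. Then
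\[
\|Sg\|\ll(\log q)\|g\|+L^n\|g^\flat\|.
\]
\end{proposition}
\begin{proof}
We have $\|Sg^\flat\|\ll L^n\|g^\flat\|$, and $g-g^\flat$ satisfies the same support condition. So we may assume that $g^\flat=0$. Decompose $g$ into terminal modes and put $g'=hg$. By \eqref{eq:additive} and Lemma \ref{lem:ends}, it is enough to show that
\begin{equation}\label{eq:goal}
\sum_\xi\|\Delta^{(m)}g'_\xi\|^2\ll(\log q)\|g\|^2.
\end{equation}

By Lemma \ref{lem:frequency} with $j=1$, the restrictions of the $g'_\xi$ to the sets $\|\xi\|_x>q$ have total squared norm $O(q^{-2}\|g\|^2)$. Lemma \ref{lem:middle}(a) gives $\|\Delta^{(m)}\|\ll1+\sum|c_\ell|\ll q$, so their contribution to \eqref{eq:goal} is acceptable.

We claim that if $g'_\xi(x)\ne0$ and $\|\xi\|_x\le q$, then the minima of the lattices in all blocks lie between $q^{-O(1)}$ and $q^{O(1)}$. By Lemma \ref{lem:frequency}, each $q\xi_i$ is then given in reduced bases by an integer matrix with entries of size at most $q^{O(1)}$.

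We prove the claim along the refinement process. It holds for $\xi^0$ by hypothesis. Suppose that $\xi'$ refines $\xi$, that $g'_{\xi'}(x)\ne0$ and that $\|\xi'\|_x\le q$. Then $g'_\xi(ux)\ne0$ for some $u\in N'(\A)$. The blocks of $\xi'$ carry the same lattices and norms at $x$ and at $ux$, so $\|\xi\|_{ux}\le q$ and the claim for $\xi$ applies at $ux$. The inserted subspace is thus the kernel or image of an integer matrix with entries at most $q^{O(1)}$. Hence the lattices in the two new blocks again have minima of polynomial size, which proves the claim.

For terminal $\xi$, choose a nonzero minor of maximal size in each nonzero matrix $q\xi_i$. A bad prime divides one of these minors, so there are $O(\log q)$ bad primes. Now \eqref{eq:goal} follows from Lemma \ref{lem:middle} and $\|c\|\le1$.
\end{proof}

\section{Poincar\'e series}

Let $W$ be a smooth function on $X_U$ that transforms by $\psi$ under $U(\A)$ and has compact support. Its Poincar\'e series $u$ is formed in two stages:
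\[
F(x)=\sum_{\gamma\in U(\Q)\backslash\Mir(\Q)}W(\gamma x),\qquad u(x)=\sum_{\gamma\in P_1(\Q)\backslash G(\Q)}F(\gamma x).
\]
Both sums are locally finite, and the map $W\mapsto u$ commutes with right translations. The first stage is an isometry into $L^2(X_{P_1})$. This follows from Parseval's identity applied to the columns of $U$ one at a time, as in the Fourier expansion of a cusp form \cite{Sk}.

\begin{lemma}\label{lem:poincare}
Suppose that $r_1^-\le R$ on the support of $W$.
\begin{enumerate}
\item[(a)] For every $y\geq 1$ we have $\int_{\varrho_n\le y}|u|^2\ll(y+R)^n\|W\|^2$.
\item[(b)] The constant term of $u$ along $U_k$ vanishes wherever $r_k^+>R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The terms $F(\gamma x)$ are indexed by the lines $V_1\gamma$. A line contributes only if it contains a nonzero vector of $\Lambda_x$ of length at most $R$. The number of such vectors is
\[
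\ll\prod_i(1+R/\varrho_i)\ll\prod_i(\varrho_i+R).
\]
Part (a) follows by Cauchy's inequality and unfolding.

If $r_k^+(x)>R$, then only lines in $V_k$ contribute on $U_k(\A)x$. These are represented by elements of $P_k(\Q)$, which normalize $U_k$. So for (b) it suffices to show that $F$ has zero constant term along $U_k$. By unfolding, this holds if $\psi$ is nontrivial on $U\cap\gamma U_k\gamma^{-1}$ for every $\gamma\in\Mir(\Q)$. After multiplying $\gamma$ on the left by an element of $U(\Q)$, the space $V_k\gamma^{-1}$ is spanned by $\{e_i:i\in I\}$ for a proper subset $I$ containing $n$. Choose $i\notin I$ with $i+1\in I$. Then the simple root subgroup $(i,i+1)$ lies in $\gamma U_k\gamma^{-1}$, as required.
\end{proof}

We call $W_0$ \emph{basic} if $W_0(zu\mathbf{y}\mathbf{k})=\psi(u)E(\mathbf y)$ for $z\in Z(\A)$, $u\in U(\A)$, $\mathbf k\in\K$ and positive diagonal $\mathbf y\in\SL_n(\R)$, and $W_0$ vanishes elsewhere. Here $E$ is a smooth compactly supported function independent of $q$. Let $u_0$ be the Poincar\'e series of $W_0$. On the support of $W_0$ we have
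\begin{equation}\label{eq:basic}
r_1^-\asymp Q^{-1/n},\qquad\varrho_2\asymp\dots\asymp\varrho_n\asymp q^{1/n}.
\end{equation}
At most one line contributes to $u_0(x)$, and therefore $\|u_0\|=\|W_0\|\ll1$.

\begin{proposition}\label{prop:norm}
If $W_0$ is basic and $L^\nu\le Q$, then $\|S^\nu u_0\|\ll q^{O(\eta)}$.
\end{proposition}
\begin{proof}
Note that $\nu\le n/\eta$ is bounded. Put $W_\nu=S^\nu W_0$, so that $u_\nu=S^\nu u_0$ is its Poincar\'e series. No prime $\ell$ is bad on the support of $W_0$, and each application of $S$ creates at most one bad prime other than $p$. Lemma \ref{lem:middle} with $m=n$ gives $\|W_\nu\|\ll1$. Because of the factor $h$, it also gives $\|DW_\nu\|\ll_D1$.

Applying $S$ moves the support as follows. The lattice is replaced by a superlattice of index at most $L^{1+\eta}$, it is changed by a bounded amount at $p$, and its norm is distorted by a factor $O(L^\eta)$. Since the covolume is normalized to be one, passing to a superlattice of index $d$ multiplies $r_1^-$ by at most $d^{1/n}$. By \eqref{eq:basic}, on the support of $W_\nu$ we have
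\[
r_1^-\ll(L^{(1+\eta)\nu}/Q)^{1/n}L^{\eta\nu}\le Q^{2\eta}.
\]
So Lemma \ref{lem:poincare} applies with $R=Q^{3\eta}$. Also, all the $\varrho_i$ lie between $q^{-O(1)}$ and $q^{O(1)}$ on the support of $u_\nu$. Lemma \ref{lem:poincare}(a) then gives the crude bound
\begin{equation}\label{eq:crude}
\|Du_\nu\|\ll_Dq^{O(1)}.
\end{equation}

Now suppose that $L^{\nu+1}\le Q$. Outside the images of the sets $\cR_k(L^6,R)$ we have $\varrho_n\ll q^{O(\eta)}$ by Lemma \ref{lem:regions}. There $u_{\nu+1}$ has norm $\ll q^{O(\eta)}$, by Lemma \ref{lem:poincare}(a).

To treat $\cR_k(L^6,R)$, let $g\in L^2(X_{P_k})$ be the restriction of $u_\nu$ to the larger set $\cR_k(L,R)$. Then $\|g\|\le\|u_\nu\|$ by Lemma \ref{lem:regions}. The operator $S$ changes $r_k^\pm$ by factors of at most $L^2$, so
\[
u_{\nu+1}=Sg\qquad\text{on }\cR_k(L^6,R).
\]
The constant term of $g$ along $U_k$ vanishes by Lemma \ref{lem:poincare}(b). If $\xi^0\ne0$ is integral at $x\in\cR_k(L,R)$, then $\|\xi^0\|_x\ge r_k^+/r_k^-\ge L$. By Lemma \ref{lem:frequency} applied to $u_\nu$, and by \eqref{eq:crude}, we get $\|g^\flat\|\ll_jL^{-j}q^{O(1)}$ for every $j$. Proposition \ref{prop:cusp} now gives $\|Sg\|\ll(\log q)\|u_\nu\|+1$.

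Adding up the regions, we obtain
\[
\|u_{\nu+1}\|\ll q^{O(\eta)}+(\log q)\|u_\nu\|.
\]
The number of steps is bounded and $\|u_0\|\ll1$, so the proposition follows.
\end{proof}

\section{The density theorem}

Only $O(1)$ members of $\cF_T(q)$ are unramified at $q$. Let $\cF^*$ be the set of the others, and let $\varphi_\pi$ be the $L^2$-normalized newform of $\pi\in\cF^*$. We first recall the standard lower bound for the spectral weights, as in \cite{Bl}.

\begin{lemma}\label{lem:weights}
There are finitely many basic functions, with $E$ independent of $q$, such that for every $\pi\in\cF^*$ one of their Poincar\'e series satisfies $|\langle u_0,\varphi_\pi\rangle|^2\gg Q^{-1}q^{-\eta}$.
\end{lemma}
\begin{proof}
On $\SL_n(\R)$ the Whittaker coefficient of $\varphi_\pi$ is $C_\pi\mathcal W_\mu$, where $\mathcal W_\mu$ is Jacquet's Whittaker function and $\mu=\mu_\pi$. The Rankin--Selberg method gives
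\[
1\ll Q\,|C_\pi|^2\operatorname*{Res}_{s=1}L(s,\pi\times\widetilde\pi),
\]
and the residue is $O(q^\eta)$ by \cite{Li}. Unfolding gives $\langle u_0,\varphi_\pi\rangle=\overline{C_\pi}\langle E,\mathcal W_\mu\rangle$. The parameter $\mu$ lies in a fixed compact set on which $\mathcal W_\mu$ is nonzero and depends continuously on $\mu$. So finitely many functions $E$ ensure that $|\langle E,\mathcal W_\mu\rangle|\gg1$ for at least one of them.
\end{proof}

Next we show that the correction term $Y$ seldom interferes with $\Theta$.

\begin{lemma}\label{lem:few}
The number of $\pi\in\cF^*$ with $|Y(\pi)|\ge L^{\sigma-\eta}$ is $\ll q^{O(\eta)}$.
\end{lemma}
\begin{proof}
We may assume that $c\ne0$. Put $Y_1=Y/\|c\|$, and let $\nu$ be the least integer with $L^\nu\ge q^{3n^2}$. Let $W_0$ be basic and let $u$ be the Poincar\'e series of $W=Y_1^\nu W_0$. As in the proof of Proposition \ref{prop:norm}, we have $\|W\|\ll1$ and $\|u\|\ll q^{O(1)}$. Moreover $r_1^-\le R$ on the support of $W$, where $R^n\asymp L^{(1+\eta)\nu}/Q$. Note that $R\gg q^{2n}$.

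Let $\varphi$ be a unit vector in the span of the $\varphi_\pi$. These are $\SO(n)$-invariant and have bounded Casimir eigenvalues, so $\|D\varphi\|\ll_D1$ for all $D$. The constant terms of $\varphi$ vanish. On $\cR_k(q^2,0)$, every nonzero $\xi^0$ with $q\xi^0$ integral has norm at least $q$. By Lemma \ref{lem:frequency}, the norm of $\varphi$ on this set is $O_j(q^{-j})$ for every $j$.

Outside these sets we have $\varrho_n\ll q^{2n}$. So Lemma \ref{lem:poincare}(a) gives $|\langle u,\varphi\rangle|^2\ll R^n$. Taking the supremum over $\varphi$ and using Lemma \ref{lem:weights}, we find that
\[
\sum_{\pi\in\cF^*}|Y_1(\pi)|^{2\nu}\ll q^\eta L^{(1+\eta)\nu}.
\]
By \eqref{eq:c}, each $\pi$ that we are counting has $|Y_1(\pi)|\ge L^{1/2-4\eta}$. Their number is therefore $\ll q^\eta L^{9\eta\nu}\ll q^{O(\eta)}$.
\end{proof}

\begin{theorem}\label{thm:density}
Let $n\ge3$, let $p$ be a prime, and let $T,\varepsilon>0$. For all primes $q\ne p$ and all $0\le\sigma\le\frac12$,
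\[
N_p(\sigma;q,T)\ll_{n,p,T,\varepsilon}q^{(n-1)(1-2\sigma)+\varepsilon}.
\]
\end{theorem}
\begin{proof}
Since $\eta$ is arbitrarily small, it suffices to prove the following for each $\sigma\in\eta\Z\cap[0,\frac12]$ and large $q$: the number of $\pi\in\cF^*$ with $\sigma\le\sigma_p(\pi)<\sigma+\eta$ is $\ll Q^{1-2\sigma}q^{O(\eta)}$.

Define $e_0$ by $p^{e_0}\le q^\eta<p^{e_0+1}$. Tur\'an's second main theorem \cite{Tu} states that
\[
\max_{e_0<e\le e_0+n}\Big|\sum_{j=1}^n\alpha_j^e\Big|\gg_n(e_0+n)^{-n}\max_j|\alpha_j|^{e_0}
\]
whenever $\max|\alpha_j|\ge1$. So each of our $\pi$ satisfies $|a_\pi(L)|\ge2L^{\sigma-\eta}$ for one of the $n$ values $L=p^e$. We may fix this value of $L$, and also the basic function supplied by Lemma \ref{lem:weights}.

Discard the $q^{O(\eta)}$ forms counted in Lemma \ref{lem:few}. The remaining ones have $|\Delta(\pi)|\ge L^{\sigma-\eta}$. By \eqref{eq:h} and \eqref{eq:A}, they satisfy $|S(\pi)|\gg L^{\sigma-2\eta}$. Take the largest $\nu$ with $L^\nu\le Q$. Then $L^\nu>Q/L$, and for each remaining form
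\[
|\langle S^\nu u_0,\varphi_\pi\rangle|^2=|S(\pi)|^{2\nu}|\langle u_0,\varphi_\pi\rangle|^2\gg Q^{2\sigma-1}q^{-O(\eta)}.
\]
By Bessel's inequality and Proposition \ref{prop:norm}, the sum of the left side over $\pi$ is $\ll q^{O(\eta)}$. This gives the required bound.
\end{proof}

\begin{corollary}\label{cor:mean}
The estimate \eqref{eq:mean} holds for all $\nu\ge0$ and all primes $q\ne p$.
\end{corollary}
\begin{proof}
The eigenvalue $\lambda_\pi(p^\nu)$ is the complete symmetric polynomial of degree $\nu$ in the Satake parameters. Hence $|\lambda_\pi(p^\nu)|\le(\nu+1)^np^{\nu\sigma_p(\pi)}$. Divide $[0,\frac12]$ into short intervals and apply Theorem \ref{thm:density} to each. The result follows from $Q^{1-2\sigma}(p^\nu)^{2\sigma}\le Q+p^\nu$.
\end{proof}

\end{document}
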